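# Subgroup growth rates of finitely presented groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s_n(\Gamma)$ be the number of subgroups of index at most $n$ in a group $\Gamma$. We ask which values the limit of $\log s_n(\Gamma)/(n\log n)$ can take when $\Gamma$ is finitely presented. To our knowledge, all the values computed so far are rational. We show that every non-negative real number which is the supremum of a computable sequence of rationals occurs. This includes all non-negative algebraic numbers, $\pi$, $e$, and numbers whose digits no algorithm can compute. The proof counts subgroups through labeled graphs obtained by superposing several structures on one vertex set, and turns their growth rate into the optimum of a packing problem.

## 1 Introduction

The number $s_n(\Gamma)$ of subgroups of index at most $n$ is a basic invariant of a finitely generated group $\Gamma$ [18]. It is at most a fixed power of $n!$, and many groups of geometric origin grow on that scale. The first quantity to determine is then the *growth rate*
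$$\mu(\Gamma)=\lim_{n\to\infty}\frac{\log s_n(\Gamma)}{n\log n},$$
when the limit exists.

The objective of this paper is to find which numbers are growth rates of finitely presented groups, and first of all whether they must be rational. Call a real number *lower semicomputable* if it is the supremum of a computable sequence of rationals. We prove that **every non-negative lower semicomputable number is the growth rate of a finitely presented group** (Theorem 6.3).

Growth rates have been computed for many families. In 1949, Hall [9] counted the finite index subgroups of a free group of rank $r$, whose rate is $r-1$. In 1996, Müller [19] treated free products of finite groups. In 2002 and 2004, Müller and Puchta [20] and Liebeck and Shalev [16] treated surface groups and Fuchsian groups. In all these cases the rate is minus the Euler characteristic. In 2010, Schlage-Puchta [23] proved that the rate of a virtually free group, defined as an upper limit, is rational and computable, and that every non-negative rational occurs. Rational values were later found for Baumslag–Solitar groups [14], torus knot groups [3] and right-angled Artin groups [2].

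In [2], Baik, Petri and Raimbault raise the general problem of whether the limit exists and can be computed from known invariants of the group. Without finite presentability, subgroup growth is very flexible, as shown by Pyber [22] and by Kassabov and Nikolov [13]. Among finitely presented groups, we know of no earlier irrational rate. Our theorem shows that no rational-valued or algebraic-valued invariant gives the rate in general, and that the rate of a single group may be uncomputable. It is analogous to the results of Austin [1] and Grabowski [7] on $\ell^2$-Betti numbers, and of Hochman and Meyerovitch [10] on entropies of subshifts.

Our presentation in terms of labeled graphs follows the work of Bassino, Nicaud and Weil [4] on $\mathsf{PSL}_2(\mathbb Z)$. They view a subgroup as a rooted connected graph, label its vertices, and obtain the labeled graphs by superposing two independent structures, one for each generator. Each structure is counted separately and connectedness is handled afterwards. The exponents then add up, to $\frac12+\frac23-1=\frac16$.

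We use a similar decomposition for groups in which the structures can be chosen independently only if their supports avoid each other (Section 2). The exponents still add up, and the best total is the optimal density of a packing (Section 3). Two digressions follow. Section 4 shows that the value of any local optimization problem on the finite actions of a finitely presented group is a growth rate, up to a controlled rational shift. Section 5 builds a group whose finite quotients recognize the dyadic numbers below a given real. The two are combined in Section 6.

## 2 Combinatorial description of the subgroups of a packing group

### 2.1 Labeled graphs

Groups act on sets on the right, and $[n]=\{1,\dots,n\}$. Given generators of $\Gamma$, we draw a finite $\Gamma$-set as a graph with an edge from $x$ to $xs$ for each generator $s$. The graph is *labeled* if its vertex set is $[n]$. The number of labeled graphs is $h_n(\Gamma)=|\mathrm{Hom}(\Gamma,\mathfrak S_n)|$.

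Subgroups of index $n$ correspond to isomorphism classes of rooted connected graphs with $n$ vertices. Each class has $(n-1)!$ labelings in which the root is $1$. Therefore
$$s_n(\Gamma)\le\sum_{k\le n}\frac{h_k(\Gamma)}{(k-1)!}.\tag{1}$$

### 2.2 Packing problems

Let $\Lambda$ be a finitely presented group. A *packing problem* over $\Lambda$ consists of:

- a finite non-empty set of *colors*;
- a positive rational *weight* $w_i$ for each color $i$;
- a finite set of *conflicts* $(i,g,j)$, where $i\ne j$ are colors and $g\in\Lambda$.

A *packing* of a finite non-empty $\Lambda$-set $X$ is a family of subsets $A_i\subseteq X$ such that $A_ig\cap A_j=\emptyset$ for each conflict $(i,g,j)$. Its *density* is $\sum_i w_i|A_i|/|X|$. We let $\alpha(X)$ be the largest density of a packing of $X$.

Suppose that the weights are integers. Replace each color $i$ by $w_i$ copies of weight $1$, each with the conflicts of $i$. This does not change $\alpha(X)$, because the sets given to the copies can all be replaced by their union. Number the new colors $1,\dots,m$. Since $(i,g,j)$ and $(j,g^{-1},i)$ impose the same condition, we may assume that $i<j$ in every conflict. The *packing group* is the finitely presented group
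$$\Gamma=\big\langle \Lambda,\ t_1,\dots,t_m\ \big|\ [g^{-1}t_ig,\ t_j]=1\ \text{ for each conflict }(i,g,j)\big\rangle .$$

**Example 2.1.** If $\Lambda$ is trivial, the conflicts form a graph on the colors. Then $\Gamma$ is the right-angled Artin group of that graph, and $\alpha(X)$ is its independence number.

A labeled graph for $\Gamma$ is thus the superposition of a labeled graph for $\Lambda$ and of $m$ permutations. On a packing, these permutations are independent.

**Lemma 2.2.** *Let $(A_i)$ be a packing of $X$. Any permutations $t_1,\dots,t_m$ of $X$, with $t_i$ supported in $A_i$, extend the action of $\Lambda$ to an action of $\Gamma$.*

**Proof.** For a conflict $(i,g,j)$, the permutations $g^{-1}t_ig$ and $t_j$ are supported in the disjoint sets $A_ig$ and $A_j$. So they commute. ∎

## 3 Counting strategy for packing groups

In this section $\Gamma$ is a packing group, with colors $1,\dots,m$ of weight $1$.

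### 3.1 Counting connected superpositions

**Proposition 3.1.** *For every finite transitive $\Lambda$-set $X$,*
$$\liminf_n\frac{\log s_n(\Gamma)}{n\log n}\ \ge\ \alpha(X)-\frac1{|X|}.$$

**Proof.** Let $(A_i)$ be an optimal packing and let $r=\sum|A_i|=\alpha(X)|X|$, so that $r\ge1$. Let $\Lambda$ act on $X\times[k]$ through the first coordinate. For each $i$ and each $x\in A_i$, let $t_i$ act on $\{x\}\times[k]$ by an arbitrary permutation, and let it act trivially elsewhere. By Lemma 2.2, each choice of these $r$ permutations defines an action of $\Gamma$. The graph is connected if the first permutation is a $k$-cycle. This gives $(k-1)!\,k!^{\,r-1}$ connected graphs.

Root them all at $(x_0,1)$. Their projections to $X$ are equivariant, where the $t_i$ act trivially on $X$. A rooted isomorphism between two of them therefore preserves the first coordinate. As it commutes with $\Lambda$, it is given by a single permutation of $[k]$ fixing $1$. So each subgroup is obtained at most $(k-1)!$ times, and $\Gamma$ has at least $k!^{\,r-1}$ subgroups of index $k|X|$. Take $k=\lfloor n/|X|\rfloor$. ∎

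### 3.2 Counting all superpositions

Commuting permutations need not have disjoint supports. The next result shows that the other solutions do not raise the exponent. The separation of large and small orbits in its proof follows [2], where the case of Example 2.1 is treated.

**Proposition 3.2.** *For every $\epsilon>0$ there is a constant $C$ such that each action of $\Lambda$ on $X=[n]$ extends to $\Gamma$ in at most $C^n\,n^{(\alpha(X)+\epsilon)n}$ ways.*

**Proof.** Fix an integer $K\ge m/\epsilon$. Let $\ell$ bound the word length of the elements $g$ occurring in conflicts, and let $\rho=K(2\ell+1)$. We encode an extension $(t_1,\dots,t_m)$ by a sequence of records.

During the encoding we maintain sets $A_1,\dots,A_m$, initially empty, and a graph $\mathcal G$, initially the graph of the $\Lambda$-set $X$. The edges added to $\mathcal G$ are called *paid*. Distances in $\mathcal G$ ignore orientations.

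We treat $j=1,\dots,m$ in turn. Let $L_j$ be the group generated by the permutations $g^{-1}t_ig$, for the conflicts $(i,g,j)$ with last entry $j$. It is determined by $t_1,\dots,t_{j-1}$. Since $t_j$ commutes with $L_j$, it is determined by its value at one point of each $L_j$-orbit. Call $x$ *free* if $x\notin A_ig$ for all these conflicts. We go through the orbits $O$ in the order of their least elements.

1. If $|O|>K$, we record the vertex $xt_j$, where $x=\min O$.
2. If $|O|\le K$, let $x$ be the least free point of $O$. If $\mathcal G$ contains a path of length at most $\rho$ from $x$ to $xt_j$, we record the word labeling such a path.
3. Otherwise we record the vertex $xt_j$, put $x$ in $A_j$, and add to $\mathcal G$ a paid edge from $x$ to $xt_j$, labeled $t_j$.

We must check that an orbit $O$ with $|O|\le K$ contains a free point. Suppose it does not. Then each $x\in O$ satisfies $xg^{-1}\in A_i$ for some conflict $(i,g,j)$. The point $x'=xg^{-1}t_ig$ lies in $O$. It is reached from $x$ by a path of length at most $2\ell+1$ in $\mathcal G$, which contains exactly one paid edge and crosses it forwards. Iterating $x\mapsto x'$ produces a closed path of length at most $\rho$. This path contains a paid edge, and crosses all its paid edges forwards.

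Let $e$ be the most recently paid edge on this closed path. Follow the path from the end of a crossing of $e$ to the start of the next one, cyclically. This joins the two ends of $e$ by at most $\rho$ edges, all of which were in $\mathcal G$ before $e$ was added. So $e$ would have fallen under rule 2, a contradiction.

The records, together with the number of the rule used for each, allow one to rerun the procedure and recover $t_1,\dots,t_m$. There are at most $mn$ records, and those of rule 2 range over a fixed finite set. Rule 1 is used at most $mn/K\le\epsilon n$ times. Only free points are put in $A_j$, so the final family $(A_j)$ is a packing. Hence rule 3 is used at most $\alpha(X)n$ times, and the bound follows. ∎

## 4 Combinatorial digression: local optimization problems

A *local problem* over a finitely presented group $\Lambda$ consists of a finite alphabet $\Sigma$, a finite *window* $W\subseteq\Lambda$, and an *objective* $\varphi\colon\Sigma^W\to\mathbb Q$. A *marking* of a finite non-empty $\Lambda$-set $X$ is a map $f\colon X\to\Sigma$. Its *score* is the average over $x\in X$ of $\varphi\big((f(xg))_{g\in W}\big)$. Let $\mathrm{val}(X)$ be the best score on $X$. The *value* of the problem is $\mathrm{val}=\sup_X\mathrm{val}(X)$.

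A score is a weighted average of the scores on the orbits, so transitive sets suffice in this supremum. Pulling a marking back along an equivariant map of transitive sets preserves its score.

### 4.1 From local problems to packings

**Lemma 4.1.** *Suppose that $0\le\varphi\le M$, and let $c\ge|W|M$ be a positive rational. There is a packing problem over $\Lambda$ such that $\alpha(X)=c+\mathrm{val}(X)$ for all $X$.*

**Proof.** The colors are the letters $\lambda\in\Sigma$, of weight $c$, and the patterns $P\in\Sigma^W$ with $\varphi(P)>0$, of weight $\varphi(P)$. The conflicts are:

- $(\lambda,1,\lambda')$ for $\lambda\neq\lambda'$;
- $(P,1,P')$ for $P\ne P'$;
- $(P,g,\lambda)$ for $g\in W$ and $\lambda\ne P(g)$.

A marking gives a packing whose density is $c$ plus its score.

Conversely, take a packing, and suppose that some vertex $x$ carries no letter. Give it one, and remove the patterns carried by the vertices $xg^{-1}$, $g\in W$. The total weight gains $c$ and loses at most $|W|M$. After repeating this, the letters form a marking, and every remaining pattern agrees with that marking. So the density is at most $c+\mathrm{val}(X)$. ∎

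### 4.2 Dividing a growth rate

Packing groups require integer weights. To clear denominators we use the following lemma. It relies on a theorem of Lubotzky [17]: for an absolute constant $c_0$, there are at most $q^{c_0r\log q}$ isomorphism classes of $r$-generated groups of order $q$.

**Lemma 4.2.** *If $\Gamma$ is finitely presented and has growth rate $\mu$, then the finitely presented group $\Gamma\wr\mathbb Z_N=\Gamma^N\rtimes\mathbb Z_N$ has growth rate $\mu/N$.*

**Proof.** The subgroups $H\times\Gamma^{N-1}$ show that $s_n(\Gamma\wr\mathbb Z_N)\ge s_{\lfloor n/N\rfloor}(\Gamma)$. It suffices to prove the reverse inequality up to a factor $e^{O(n)}$.

Let $H$ have index at most $n$ in the wreath product, and let $H_0=H\cap\Gamma^N$. Given $H_0$, there are at most $Nn$ choices for $H$, since $H/H_0$ is cyclic. Let $P_j$ be the projection of $H_0$ to the $j$-th factor, and let $K_j$ be its intersection with that factor. Put $n_j=[\Gamma:P_j]$. Then $\prod n_j\le n$, and $K_j$ is normal in $P_j$, of index at most $n/n_j$.

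The group $P_j$ has $O(n_j)$ generators. By Lubotzky's theorem, the number of choices for $K_j$, given $P_j$, is at most
$$n\exp\!\big(O\big(n_j(1+\log(n/n_j))^2\big)\big)=e^{O(n)}.$$
Given all the $P_j$ and $K_j$, the group $H_0$ corresponds to a subgroup of $\prod P_j/K_j$. This product has order at most $n^N$, so there are $e^{O(\log^2n)}$ choices.

It remains to count the $P_j$. If $H\not\le\Gamma^N$, an element of $H$ permutes the factors without fixed point and normalizes $H_0$. Then each value $n_j$ occurs at least twice, so all the $n_j$ are at most $\sqrt n$. If $H\le\Gamma^N$, then $\prod n_j\le n/N$, and at most one $n_j$ exceeds $\sqrt n$. As $\Gamma$ has $e^{O(n)}$ subgroups of index at most $\sqrt n$, the result follows. ∎

### 4.3 Values are growth rates

We have no control on the number of actions of $\Lambda$ itself. We neutralize it by adding a central direction in which short cycles are penalized.

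**Theorem 4.3.** *Consider a local problem over a finitely presented group $\Lambda$, with $|\varphi|\le M$ for a rational $M>0$. For all rationals $\rho>0$ and $c\ge(3|W|+8)M$, the number $\rho\,(\mathrm{val}+c)$ is the growth rate of a finitely presented group.*

**Proof.** Multiplying $\varphi$, $M$ and $c$ by $\rho$, we may assume that $\rho=1$. Let
$$\Lambda'=\Lambda\times\langle\sigma,\tau\mid\tau\sigma\tau^{-1}=\sigma^2\rangle .$$
In a finite $\Lambda'$-set $X$, the permutation $\sigma$ is conjugate to its square, so its cycles have odd length. Let $\mathrm{cyc}(X)$ be their number.

Add a bit $f'(x)$ to the marking, and consider the objective
$$\varphi'=\varphi+M+M\,|f'(x\sigma)-f'(x)|.$$
It takes values in $[0,3M]$, and its window has at most $|W|+2$ elements. Apply Lemma 4.1 to it, with the constant $c-2M$. On each cycle of $\sigma$, two consecutive bits must be equal. The resulting packing problem therefore satisfies
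$$\alpha(X)\le \mathrm{val}+c-M\,\frac{\mathrm{cyc}(X)}{|X|}.\tag{2}$$

For odd $\ell$, let $\sigma$ and $\tau$ act on $\mathbb Z/\ell\mathbb Z$ by adding $1$ and by halving. If $X_0$ is a finite transitive $\Lambda$-set, then $X_0\times\mathbb Z/\ell\mathbb Z$ is a transitive $\Lambda'$-set, and
$$\alpha(X_0\times\mathbb Z/\ell\mathbb Z)\ge\mathrm{val}(X_0)+c-M/\ell.\tag{3}$$

Suppose that $\Lambda$ has $d$ generators. Multiply the weights by an integer $N\ge(d+1)/M$ that makes them all integers, and let $\Gamma$ be the packing group over $\Lambda'$. By (3) and Proposition 3.1, the lower limit of $\log s_n(\Gamma)/(n\log n)$ is at least $N(\mathrm{val}+c)$.

For the upper bound, we build an action of $\Gamma$ on $X=[n]$ in three steps.

- There are at most $n!$ choices for $\sigma$.
- Given $\sigma$, each of $\tau$ and the $d$ generators of $\Lambda$ is determined by its value at one point of each cycle of $\sigma$. This leaves at most $n^{(d+1)\mathrm{cyc}(X)}$ choices.
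- By (2) and Proposition 3.2, there are at most $C^n\,n^{(N(\mathrm{val}+c)+\epsilon)n-NM\mathrm{cyc}(X)}$ extensions to $\Gamma$.

Since $NM\ge d+1$, we get $h_n(\Gamma)\le n!\,C^n\,n^{(N(\mathrm{val}+c)+\epsilon)n}$ for every $\epsilon>0$, with $C$ depending on $\epsilon$. By (1), $\mu(\Gamma)=N(\mathrm{val}+c)$. Lemma 4.2 completes the proof. ∎

## 5 Algebraic digression: computing in finite quotients

We now fix a lower semicomputable number $\beta\in(0,1)$. Let $\beta=\sum_j b_j2^{-j}$ be its binary expansion with infinitely many digits $1$. For a binary word $u=u_1\cdots u_k$, put $[u]=\sum_j u_j2^{-j}$. The set of words with $[u]<\beta$ is recursively enumerable, and it contains every prefix of $b_1b_2\cdots$.

We also fix an integer $m\geq1$, and put
$$p=b_1\cdots b_m,\qquad \beta_m=2^m(\beta-[p])\in(0,1].$$
Thus $[pu]<\beta$ if and only if $[u]<\beta_m$. The ring and the group constructed below do not depend on $m$.

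### 5.1 A ring

We write a deterministic Turing machine as a finite set of rewriting rules $L\to L'$, each side containing one state symbol. A *configuration* is a word $\triangleright\, x\,q\,y\,\triangleleft$, where $q$ is a state and $x,y$ are words in the tape letters. Applying a rule to a configuration, forwards or backwards, gives a configuration. At most one rule applies forwards.

Let $\ell_0,\ell_1$ be the input letters and let $q_0$ be the initial state. For a binary word $u$ of length $k$, put
$$\ell_u=\ell_{u_k}\cdots\ell_{u_1},\qquad C_u=\triangleright\, q_0\,\ell_u\,\triangleleft .$$
Choose a machine that halts from $C_u$ if and only if $[u]<\beta$. We arrange that $C_u$ is the only configuration containing $q_0$ that leads to the last configuration of this computation. For this, the machine first checks that it was started on some $C_u$, and stops in a special state if not. It then keeps a copy of its input until the end.

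Let $R$ be the $\mathbb F_2$-algebra generated by the symbols of the machine, a *clock* $\chi$, a unit $a$ with its inverse, and two spare generators. The relations say that $\chi$ commutes with the symbols of the machine, and that
$$L=\chi L'\ \text{ for each rule }L\to L',\qquad \chi q_0=0 .$$
This is a finitely presented ring. The use of a counter to make infinite computations collapse in finite quotients goes back to Gurevich [8] and Slobodskoi [24]. Put
$$r_*=1-\ell_p\triangleleft a^{-1}.$$

**Lemma 5.1.**

1. *If $[u]\ge\beta$, then $C_u$ vanishes in every finite quotient ring of $R$.*
2. *For every $k$, there is a finite left $R$-module $V$, on which $R$ acts as the full algebra $\mathrm{End}_{\mathbb F_2}(V)$, and there are vectors $v_1,\dots,v_{k+1}\in V$ such that $r_*v_1=0$ and*
$$av_j=\ell_{b_{m+j}}v_j=v_{j+1},\qquad \triangleright q_0a\,v_j\neq0\qquad(1\le j\le k).$$

**Proof.** (1) The computation from $C_u$ is infinite. For every $t$ we have $C_u=\chi^tC^{(t)}$, where $C^{(t)}$ is the configuration at time $t$. In a finite quotient, $\chi^t=\chi^{t+e}$ for some $t$ and some $e\ge1$. Then $C_u=\chi^eC_u$, which is $0$ because $\chi q_0=0$.

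(2) Let $\mathcal M$ be the monoid generated by the symbols of the machine and a central element $\chi$, subject to the relations $L=\chi L'$. Suppose that the machine halts from $C_u$ after $T$ steps, in the configuration $C^{(T)}$. By determinism, every word equal to $C_u$ in $\mathcal M$ has the form $\chi^jC$, where $C$ is a configuration leading to $C^{(T)}$ in exactly $T-j$ steps. There are finitely many such pairs $(j,C)$. If $C$ contains $q_0$, then $C=C_u$ and $j=0$. So $C_u$ has finitely many two-sided divisors in $\mathcal M$, and $\chi q_0$ is not one of them.

Let $\mathcal D$ be the set of divisors of the elements $C_{b_1\cdots b_{m+j}}$, $1\le j\le k$. It is finite, and its complement in $\mathcal M$ is an ideal containing $\chi q_0$. Let $V$ have basis $\mathcal D$. Let $\mathcal M$ act by left multiplication, a product outside $\mathcal D$ being read as $0$. Put
$$v_0=1,\qquad v_j=\ell_{b_1\cdots b_{m+j-1}}\triangleleft\quad(1\le j\le k+1).$$
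These words contain no state, so they are distinct elements of $\mathcal D$. Let $a$ act by a permutation of $\mathcal D$ sending $v_j$ to $v_{j+1}$ for $0\le j\le k$. Let the spare generators act by a cyclic permutation of the basis and by the projection onto one basis vector. These two maps generate $\mathrm{End}(V)$.

Then $r_*v_1=v_1-\ell_p\triangleleft v_0=0$, and $\triangleright q_0av_j$ is the basis vector $C_{b_1\cdots b_{m+j}}$. ∎

### 5.2 A group

Let $G=\mathrm{St}_5(R)$ be the Steinberg group. It is generated by elements $e_{ij}(r)$, for $1\le i\ne j\le5$ and $r\in R$, subject to the relations of elementary matrices:

- $e_{ij}(r)e_{ij}(r')=e_{ij}(r+r')$;
- $[e_{ij}(r),e_{jk}(r')]=e_{ik}(rr')$ for $i\neq k$;
- $[e_{ij}(r),e_{kl}(r')]=1$ for $j\ne k$ and $i\ne l$.

We use two published theorems. If $R$ is a finitely presented ring and $n\ge4$, then $\mathrm{St}_n(R)$ is finitely presented (Krstić and McCool [15]). If $R$ is a finitely generated ring and $n\ge3$, then $\mathrm{St}_n(R)$ has Kazhdan's property (T) (Ershov and Jaikin-Zapirain [6]).

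In a finite quotient of $G$, the elements $r$ such that $e_{14}(r)$ is trivial form an additive subgroup of finite index in $R$. By the commutator relations, this subgroup is a two-sided ideal. Lemma 5.1(1) then gives:
$$\text{if }[u]\ge\beta,\text{ then }e_{14}(C_ua^{-1})\text{ is trivial in every finite quotient of }G.\tag{4}$$

Let $\theta$ be a product of elements $e_{45}(\cdot)$ and $e_{54}(\cdot)$ whose matrix is $\mathrm{diag}(1,1,1,a,a^{-1})$. Such a product exists by Whitehead's lemma. It normalizes the subgroup $\{e_{14}(r)e_{15}(r')\}$, which embeds in the matrix group. Therefore
$$\theta^{-1}e_{14}(r)\,\theta=e_{14}(ra).\tag{5}$$

Let $Q$ be a finite quotient of $G$. For functions $f,f'\colon Q\to\{0,1\}$, let $\|f-f'\|$ be the proportion of points where they differ. The group $G$ acts isometrically on these functions, on the left, by $(gf)(q)=f(qg)$.

Let $G_3$ be the subgroup generated by the $e_{ij}(r)$ with $i,j\le3$. It is a quotient of $\mathrm{St}_3(R)$. Fix finite generating sets $S$ of $G$ and $S_3$ of $G_3$. Since $\|f-f'\|$ is the square of a Hilbert norm, property (T) gives an integer $\kappa\ge1$, independent of $Q$ and $f$, such that
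$$\|gf-f\|\le\kappa\sum_{s\in S}\|sf-f\|\quad(g\in G),\qquad \|gf-f\|\le\kappa\sum_{s\in S_3}\|sf-f\|\quad(g\in G_3).$$

For $A\subseteq Q$, let $\partial A$ be the set of edges $(q,s)\in Q\times S$ with exactly one end in $A$. Averaging the first inequality over $g\in Q$, with $f$ the indicator of $A$, yields
$$\min(|A|,|Q\setminus A|)\le\kappa\,|\partial A|.\tag{6}$$
The second inequality and the relation $e_{14}(rr_0)=[e_{12}(r),e_{24}(r_0)]$ yield, for all $r,r_0\in R$,
$$\|e_{14}(rr_0)f-f\|\le2\kappa\sum_{s\in S_3}\|sf-f\|+2\,\|e_{24}(r_0)f-f\|.\tag{7}$$
The right side of (7) does not depend on $r$. This is what allows a local test to control arbitrarily long words.

## 6 Growth rates of finitely presented groups

### 6.1 A local problem of value $\beta_m$

Let $\Lambda=G\times F$, where $F$ is free on $\gamma_0,\gamma_1$. A marking assigns to each vertex $x$ three bits $i(x)$, $d(x)$, $f(x)$, and integers $\omega(x,s)\in[-\kappa,\kappa]$ for $s\in S$.

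Informally, the bit $i$ selects paths in the direction of $F$, and the bits $d$ along a path spell a binary expansion. The bits $f$ certify that this expansion stays below $\beta_m$. The flow $\omega$ serves to test an average locally.

At a vertex $x$, write $i=i(x)$ and $d=d(x)$, and put
$$\Delta(g,g')=|f(xg)-f(xg')|,\qquad \operatorname{div}\omega=\sum_{s\in S}\big(\omega(x,s)-\omega(xs^{-1},s)\big).$$
Let $z=e_{14}(\triangleright q_0a)$. We define two error terms:
$$\varepsilon=\sum_{s\in S_3}\Delta(s,1)+\Delta\big(e_{24}(a-\ell_d),1\big)+\Delta(\gamma_i,\theta)+\max\big(0,\ 1-2\Delta(z,1)-\operatorname{div}\omega\big),$$
$$\varepsilon_*=\Delta\big(e_{24}(r_*)\gamma_{1-i},\ \gamma_{1-i}\big).$$
Put $K=28\kappa$ and $\varphi_0=d-K(\varepsilon+\varepsilon_*)$. Let $M_0$ be an integer bound for $|\varphi_0|$ that does not depend on $m$. The objective is
$$\varphi=\varphi_0-2\kappa M_0\sum_{s\in S}\big(|i(xs)-i(x)|+|d(xs)-d(x)|\big).$$
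Only the element $r_*$ depends on $m$. So the size of the window and $\max|\varphi|$ are bounded independently of $m$.

**Proposition 6.1.** *The value of this problem is at most $\beta_m$.*

**Proof.** Every finite transitive $\Lambda$-set is an equivariant image of a transitive set $Q\times Y$, where $Q$ is a finite quotient of $G$ and $Y$ is a finite $F$-set. So it suffices to bound the score of a marking of $Q\times Y$. We call the sets $Q\times\{y\}$ *fibers*.

*Step 1: the bits $i$ and $d$.* Replace each of these two bits by its majority value on each fiber. By (6), the number of changes is at most $\kappa$ times the number of disagreements counted by the last term of $\varphi$. Each change affects $\varphi_0$ at one vertex, by at most $2M_0$. After the replacement the last term of $\varphi$ vanishes, so the score has not decreased. We may therefore assume that $i$ and $d$ are functions of $y$.

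Write $f_y$ for the restriction of $f$ to the fiber over $y$, and put
$$\pi(y)=y\gamma_{i(y)},\qquad \nu(y)=y\gamma_{1-i(y)}.$$
Let $E(y)$ and $E_*(y)$ be the averages of $\varepsilon$ and $\varepsilon_*$ on this fiber. The divergence has average zero on a fiber, so
$$E(y)\ge\sum_{s\in S_3}\|sf_y-f_y\|+\|e_{24}(a-\ell_{d(y)})f_y-f_y\|+\|f_{\pi(y)}-\theta f_y\|+\max\big(0,1-2\|zf_y-f_y\|\big),$$
$$E_*(y)=\|e_{24}(r_*)f_{\nu(y)}-f_{\nu(y)}\|.$$

*Step 2: decomposition into paths.* Let $\mathbb E$ denote the average over $y\in Y$. Since $\gamma_0$ and $\gamma_1$ permute $Y$, every function $h$ on $Y$ satisfies
$$\mathbb E\,h=\tfrac12\,\mathbb E(h\circ\nu)+\tfrac12\,\mathbb E(h\circ\pi).$$
Put $y_j=\pi^{j-1}(\nu(y))$. Iterating the identity gives $\mathbb E\,h=\mathbb E\sum_{j\ge1}2^{-j}h(y_j)$. The score is therefore the average over $y$ of
$$\sum_{j\ge1}2^{-j}d(y_j)\ -\ K\Big(E_*(y)+\sum_{j\ge1}2^{-j}E(y_j)\Big).\tag{8}$$
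We show that (8) is at most $\beta_m$ for each $y$.

Let $u_j=d(y_j)$. If $[u_1\cdots u_k]<\beta_m$ for all $k$, there is nothing to prove. Otherwise, let $u=u_1\cdots u_k$ be the shortest prefix with $[u]\ge\beta_m$. The first sum in (8) is then at most $\beta_m+2^{1-k}$. Writing $E_j=E(y_j)$, it suffices to prove that
$$E_*(y)+E_1+\dots+E_k\ \ge\ \frac1{14\kappa}.\tag{9}$$
Indeed, the subtracted term in (8) is then at least $K2^{-k}/(14\kappa)=2^{1-k}$.

*Step 3: proof of (9).* For $r\in R$, let $\delta_j(r)=\|e_{14}(r)f_{y_j}-f_{y_j}\|$. This function is subadditive in $r$. For every $r\in R$,
$$\begin{aligned}
\delta_j(ra)&\le\delta_j(r\ell_{u_j})+2\kappa E_j &&\text{by (7), with } r_0=a-\ell_{u_j},\\
\delta_{j+1}(r)&\le\delta_j(ra)+2E_j &&\text{by (5)},\\
\delta_1(r)&\le\delta_1(r\ell_p\triangleleft a^{-1})+2\kappa\big(E_1+E_*(y)\big)&&\text{by (7), with } r_0=r_* .
\end{aligned}$$
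The last term in the lower bound for $E_k$ also gives $\frac12\le\delta_k(\triangleright q_0a)+E_k$.

Starting from this, apply the first two inequalities alternately, down to $j=1$, and then the third. Since $\ell_u\ell_p=\ell_{pu}$, we obtain
$$\frac12\le\delta_1(C_{pu}\,a^{-1})+7\kappa\big(E_*(y)+E_1+\dots+E_k\big).$$
As $[pu]\ge\beta$, the first term on the right vanishes by (4). This proves (9). ∎

**Proposition 6.2.** *The value of this problem is at least $\beta_m$.*

**Proof.** Fix $k\geq1$, and take $V$ and $v_1,\dots,v_{k+2}$ from Lemma 5.1(2), applied with $k+1$. The group $G$ acts on the column space $V^5$ by elementary matrices. Its image $Q$ is $\mathrm{SL}(V^5)$, because $R$ acts as $\mathrm{End}(V)$. In particular $Q$ is transitive on the non-zero vectors.

Choose a non-zero linear form $\lambda\colon V^5\to\mathbb F_2$, and put
$$\xi_j=(0,0,0,v_j,0)^{\mathsf T},\qquad f_j(q)=\lambda(q\xi_j).$$
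For $j\le k+1$, the vector $\xi_j$ is fixed by $G_3$ and by $e_{24}(a-\ell_{b_{m+j}})$, and $\theta\xi_j=\xi_{j+1}$. The vector $\xi_1$ is also fixed by $e_{24}(r_*)$. The functions $f_j$ satisfy the same identities. Moreover $z\xi_j-\xi_j\neq0$, and $\lambda$ equals $1$ on more than half of the non-zero vectors. Hence $\|zf_j-f_j\|\ge\frac12$.

The function $q\mapsto1-2|f_j(qz)-f_j(q)|$ thus has values $\pm1$ and non-positive sum. It is bounded above by a function $h_j\colon Q\to\{-1,0,1\}$ of sum zero. By (6), $\sum_{q\in A}h_j(q)\le\kappa|\partial A|$ for every $A\subseteq Q$. By the integral max-flow min-cut theorem, there is an integer flow $\omega_j$ on the edges $Q\times S$, with $|\omega_j|\le\kappa$ and divergence $h_j$.

Let $Y=\{0,1\}^k$, and let $F$ act on it by
$$(\eta_1,\dots,\eta_k)\,\gamma_i=(\eta_2,\dots,\eta_k,\ \eta_1+i\bmod2).$$
For $y=(\eta_1,\dots,\eta_k)$, put $i(y)=1-\eta_1$. Then $\pi$ appends a $1$ and $\nu$ appends a $0$. Let $j(y)$ be one plus the number of final $1$s in $y$. We have $j(\nu(y))=1$ for all $y$, and $j(\pi(y))=j(y)+1$ unless $y=1^k$.

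Mark the fiber over $y$ with $i(y)$, with $d=b_{m+j(y)}$, and with $f_{j(y)}$ and $\omega_{j(y)}$. All the error terms vanish, except $\Delta(\gamma_i,\theta)$ on the fiber over $1^k$. For $j\le k$, a proportion $2^{-j}$ of the elements of $Y$ satisfy $j(y)=j$. The score is therefore at least $\sum_{j\le k}2^{-j}b_{m+j}-K2^{-k}$, which tends to $\beta_m$ as $k\to\infty$. ∎

### 6.2 The spectrum of growth rates

**Theorem 6.3.** *For every lower semicomputable real number $\mu\ge0$, there is a finitely presented group $\Gamma$ such that*
$$\lim_{n\to\infty}\frac{\log s_n(\Gamma)}{n\log n}=\mu .$$

**Proof.** For $\mu=0$, take the trivial group. Otherwise write $\mu=2^e\beta$, where $e$ is an integer and $\beta\in(0,1)$ is lower semicomputable.

By Propositions 6.1 and 6.2, for each $m$ there is a local problem of value $\beta_m$ over the finitely presented group $G\times F$. Its window size and its objective are bounded independently of $m$. By Theorem 4.3, there is thus a constant $c_1$, independent of $m$, with the following property: for all rationals $\rho>0$ and $c\ge c_1$, the number $\rho(\beta_m+c)$ is the growth rate of a finitely presented group.

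Take $c=2^m[b_1\cdots b_m]$, which exceeds $c_1$ for large $m$, and take $\rho=2^{e-m}$. Then $\rho(\beta_m+c)=2^e\beta=\mu$. ∎

**Corollary 6.4.** *Every non-negative computable real number is the growth rate of a finitely presented group. This holds in particular for $\sqrt2$, $\pi$ and $e$. There is also a finitely presented group whose growth rate exists and is not computable.*

**Proof.** Computable numbers are lower semicomputable. If $\mathcal H\subseteq\mathbb N$ is recursively enumerable but not recursive, then $\sum_{k\in\mathcal H}4^{-k}$ is lower semicomputable but not computable. ∎

**Remark 6.5.** If there is a hyperbolic group that is not residually finite, as announced in the preprint [21], then $\Gamma$ can be chosen hyperbolic in Theorem 6.3. Indeed, by Kapovich and Wise [12] there is then a non-elementary hyperbolic group $H$ with no proper subgroup of finite index. By Belegradek and Osin [5], every finitely presented group is the quotient of a hyperbolic group by a normal subgroup that is an image of $H$. This normal subgroup lies in every subgroup of finite index, so the numbers $s_n$ are unchanged.

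**Beyond.** Theorem 6.3 gives all that local problems can give: the value of a local problem is lower semicomputable, since finite marked $\Lambda$-sets can be enumerated. For an arbitrary finitely presented group, we only know that the sequence $s_n$ is computable. We do not know whether its growth rate always exists, or whether that rate must be lower semicomputable. A positive answer to the second question would make Theorem 6.3 an exact description of the spectrum. It would also be interesting to know whether irrational rates occur for fundamental groups of hyperbolic $3$-manifolds [11].
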